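\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Singular moduli for fields with one complex place]{Singular moduli for number fields with one complex place and for non-projective K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach archimedean singular moduli to the ring classes of a number field $k$ which is quadratic over a totally real field and has both real and complex places. This covers fields with one complex place of every even degree at least four, and all Salem fields. We prove that the product of the singular moduli over a genus is algebraic, and that a power of it lies in the genus field of $k$ and obeys the reciprocity law. For Salem fields we deduce the same statement for absolute values of multipliers of automorphisms of non-projective K3 surfaces.
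\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shintani's cones \cite{Sh} turn the values and derivatives of partial zeta functions at $s=0$ into finite expressions in special functions. Explicit signed cones were found by D\'iaz y D\'iaz and Friedman for totally real fields \cite{DF}, by Espinoza for fields with one complex place \cite{Es}, and by Espinoza and Friedman for all fields with a real place \cite{EF}. The interest of the case of one complex place comes from Stark's conjecture. It predicts that such a field has a theory resembling complex multiplication, in which analytically defined numbers are algebraic and generate class fields.

There are precise conjectures of this kind for complex cubic fields \cite{RS}\cite{BCG}, for quadratic extensions of totally real fields \cite{CD}, and for other fields with one complex place \cite{Mo}. Radchenko and Wheeler \cite{RW} recently proved that the Stark numbers of real quadratic fields are algebraic. Their equations live on the fixed points of a single unit, and we know of no substitute when the unit rank is two or more.

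Stark units generalize elliptic units. Here we study the other half of complex multiplication, the singular moduli. In the $p$-adic setting these have been defined beyond CM fields by Darmon and Vonk \cite{DV} and by Darmon, Gehrmann and Lipnowski \cite{DGL}. We work at a complex place, and define them by the integral which, for a CM field, computes the absolute value of a Borcherds product. The aim of this work is to prove that their genus products are algebraic and satisfy the reciprocity law (Theorem~\ref{Main}). The models for this result are the norm formulas of Gross and Zagier \cite{GZ} and of Bruinier, Kudla and Yang \cite{BKY} for CM fields.

When $k$ is a Salem field the theorem has a geometric meaning. The role of a CM elliptic curve is then played by a non-projective K3 surface with an automorphism of positive entropy. Such a surface has no non-constant meromorphic functions, so there is no evident reason for its multipliers to be algebraic. When there are very few fixed points, Lefschetz formulas determine the multipliers \cite{McM}\cite{IT}. Theorem~\ref{K3} and Corollary~\ref{node} give algebraicity statements with no restriction on the number of fixed points.

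The proofs can be summarized as follows.
\begin{enumerate}[\bf 1.]
\item The sum of the logarithms of the singular moduli, twisted by a genus character, is the integral of a weight one theta series of $k$. This series also comes from a second field $E$, in which the distinguished place splits.
\item For $E$, Stokes' theorem on a fundamental domain for the units reduces the integral to a finite sum of logarithms and to some boundary terms.
\item The boundary terms are logarithms of units multiplied by topological degrees, because the faces of the fundamental domain bound in a locally symmetric space.
\item A multiplier of a K3 automorphism is the holonomy of a determinant line bundle. Wall crossing and the maximum principle identify its absolute value with a power of a singular modulus.
\end{enumerate}

Inserting a logarithm into a theta integral, as in step 2, is an idea of Charollois and Li \cite{CL} for real quadratic fields, developed further in \cite{BLY}. We combine it with the forms of Kudla and Millson \cite{KM} and the transgression of Bruinier and Funke \cite{BF}. If $k$ has exactly one complex place, the series in step 1 also comes from a CM field, and one could use \cite{HM} in place of steps 2 and 3. In general there is no such CM field. Step 4 uses the abelian case of Hitchin's twistor description of monopoles \cite{Hi}, and an integral familiar in physics as the heterotic $F^4$ coupling \cite{KOP}.

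These results fall short of a full theory of complex multiplication. They concern absolute values, they reach an individual singular modulus only when there is one class per genus, and they give no new case of Stark's conjecture.

\section{The singular moduli}

Throughout, $F$ is a totally real field of degree $d\ge2$ with a distinguished real place $v$. We write $\tau=u+iy$ and $q=e^{2\pi i\tau}$. The standard fundamental domain for $\SL_2(\Z)$, truncated at height $Y$, is denoted by $\mathcal F_Y$.

\subsection{The construction}
Let $E/F$ be a quadratic extension with conjugation $\lambda\mapsto\bar\lambda$, in which at least one real place splits. Above each split real place $w$ fix an embedding $\lambda\mapsto\lambda_w$, and put $\sgn(\lambda):=\prod_w\mathrm{sign}(\lambda_w)$. Let $E^1$ be the group of elements of relative norm $1$, let $E^1_+$ consist of those which are positive at all real places, and let $V_E$ be the group of units in $E^1_+$. We write $\widehat E$ and $\widehat E^1$ for the finite adelic points.

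For $\nu\in F$ and $z$ in the product of $d$ upper half-planes, put
$$\mathbf e(\nu;z):=\exp 2\pi i\Big(\nu_v\bar z_v+\sum_{w\ne v}\nu_wz_w\Big)\qquad\text{if }\nu_v<0<\nu_w\text{ for all }w\neq v,$$
and $\mathbf e(\nu;z):=0$ otherwise. For $\delta\in F^*$ and a Schwartz function $\varphi$ on $\widehat E$, define
\begin{equation}\label{theta}
\vartheta_{E,\delta}(\varphi;z):=\frac1{[V_E:V]}\sum_{\lambda\in E^*/V}\varphi(\lambda)\,\sgn(\lambda)\,\mathbf e(\delta\lambda\bar\lambda;z),
\end{equation}
where $V\subset V_E$ is any subgroup of finite index fixing $\varphi$. This is a Hecke theta series of weight one, antiholomorphic at $v$. We write $\vartheta_{E,\delta}(\varphi;\tau)$ for its restriction to the diagonal.

Give $E$ the quadratic form $Q(\lambda):=\mathrm{Tr}_{F/\Q}(\delta\lambda\bar\lambda)$. An \emph{input} for $(E,\delta)$ is a weakly holomorphic modular form
$$B(\tau)(\lambda)=\sum_{m\gg-\infty}c(m,\lambda)q^m\qquad\big(\lambda\in L^*/L,\ \ c(m,\lambda)\in\Q\big)$$
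of weight $2-d$ for the Weil representation of some even lattice $L\subset E$. As in \cite{Bo}, the representation is the one which pairs with the theta functions of $L$ to give scalar-valued forms. We regard $B(\tau)$ as a Schwartz function on $\widehat E$. Then $y\,\vartheta_{E,\delta}(B(\tau);\tau)$ is $\SL_2(\Z)$-invariant, and we define
\begin{equation}\label{I}
I(B):=\lim_{Y\to\infty}\int_{\mathcal F_Y}\vartheta_{E,\delta}\big(B(\tau);\tau\big)\frac{du\,dy}{y},\qquad\qquad J(B):=e^{I(B)}.
\end{equation}
The limit exists because $c(m,\lambda)=O(e^{C\sqrt{|m|}})$, while the terms that survive integration in $u$ carry the factor $e^{-4\pi y|\nu_v|}$. We call $J(B)$ a \emph{singular modulus}.

The group $\widehat E^1$ acts on Schwartz functions and on inputs by $(h\varphi)(\lambda):=\varphi(h^{-1}\lambda)$. From \eqref{theta},
\begin{equation}\label{sign}
I(\gamma B)=\sgn(\gamma)\,I(B)\qquad\qquad(\gamma\in E^1).
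\end{equation}

Now let $k/F$ be such an extension in which $v$ does \emph{not} split, and embed $k$ in $\C$ above $v$. Let $B$ be an input for $(k,\delta)$ fixed by a compact open subgroup $\mathcal U\subset\widehat k^1$. By weak approximation,
$$\Cl:=k^1_+\backslash\widehat k^1/\mathcal U=k^1\backslash k^1(\A)/k^1(\R)^0\,\mathcal U .$$
The map $x\mapsto x/\bar x$ sends the id\`ele class group of $k$ onto this finite group. It therefore defines a ring class field $H\subset\C$ and an isomorphism $h\mapsto\sigma_h$ from $\Cl$ to $\mathrm{Gal}(H/k)$. A \emph{genus} is a coset of $\Cl^2$, and the \emph{genus field} $H_{\rm gen}$ is the fixed field of $\Cl^2$.

\begin{theorem}\label{Main}
For a genus $\G$ put $J_\G:=\prod_{h\in\G}J(hB)$. There is an integer $m\ge1$ such that
$$J_\G^m\in H_{\rm gen}\qquad\text{and}\qquad\sigma_h\big(J_\G^m\big)=J_{h\G}^m$$
for every genus $\G$ and every $h\in\Cl$.
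\end{theorem}

\subsection{K3 surfaces}
Let $X$ be a non-projective K3 surface with an automorphism $f$ of positive entropy $\log\varepsilon$. Put $\Lambda:=H^2(X,\Z)$ and $g:=f_*$. A \emph{root} is a vector $r\in\Lambda$ with $r^2=-2$.

The characteristic polynomial of $g$ is the minimal polynomial of $\varepsilon$ times cyclotomic factors \cite{McM}. The period $\omega$ belongs to the first factor, since otherwise $\NS:=\NS(X)$ would contain a positive vector. Hence $\NS$ is negative definite, and $T:=\NS^\perp$ spans a line over the Salem field $k:=\Q[g|_T]$. The field $F:=\Q(g+g^{-1})\subset k$ is totally real, and exactly one of its real places splits in $k$. We take for $v$ the place given by the eigenvalue on $\omega$. Replacing $f$ by a power, we assume that $g$ is the identity on $\NS$.

Fix non-zero, pairwise orthogonal classes $\ell_1,\ell_2,\ell_3\in\NS$ whose rational span contains no root. With $\LL_i$ the corresponding line bundles, put
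$$D_X:=\bigotimes_{S\subset\{1,2,3\}}\Big(\det R\Gamma\big(X,\textstyle\bigotimes_{i\in S}\LL_i\big)\Big)^{(-1)^{3-|S|}}.$$
By Riemann--Roch, multiplication by $t$ on $\LL_1$ acts on $D_X$ by $t^{\ell_2\cdot\ell_3}=1$, and similarly for $\LL_2$ and $\LL_3$. So the line $D_X$ depends only on the $\ell_i$, and $f_*$ acts on it by a number $\mu\in\C^*$.

Let $h\in\widehat k^1$ act trivially on $\NS$, and put $\Lambda_h:=\Lambda_\Q\cap h(\Lambda\otimes\widehat\Z)$. This even unimodular lattice is stable under $g$ and meets $\NS_\Q$ in $\NS$. By the Torelli theorem and the surjectivity of the period map, the lattice $\Lambda_h$, the period $\omega$ and the K\"ahler cone of $X$ define a K3 surface $X_h$, and $g$ defines an automorphism $f_h$. Let $\mu_h$ be its eigenvalue on $D_{X_h}$. Take for $\mathcal U$ the stabilizer of $\Lambda\otimes\widehat\Z$. Then $(X_h,f_h)$ and $\mu_h$ depend only on the class of $h$ in $\Cl$.

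\begin{theorem}\label{K3}
For a genus $\G$ put $M_\G:=\prod_{h\in\G}|\mu_h|$. There is an integer $m\geq1$ such that $M_\G^m\in H_{\rm gen}$ and $\sigma_h(M_\G^m)=M_{h\G}^m$ for all $\G$ and $h$.
\end{theorem}

\subsection{Corollaries of Theorems 1 and 2}

\begin{corollary}
If $\Cl^2=1$, then every $J(hB)$ in Theorem~\ref{Main} and every $|\mu_h|$ in Theorem~\ref{K3} is algebraic.
\end{corollary}

The surfaces $X_h$ all contain the same configuration of smooth rational curves, and $f_h$ preserves each of these curves.

\begin{corollary}\label{node}
Suppose $X$ contains smooth rational curves $C_1,\dots,C_5$ which are disjoint, except that $C_1$ meets $C_2$ in a point $p$. Let $a_h$ be the derivative of $f_h$ at $p$ along $C_2$. Then $\prod_{h\in\G}|a_h|$ is algebraic for every genus $\G$.
\end{corollary}

\begin{proof}
The classes
$$\ell_1:=C_1+C_3+C_4,\qquad \ell_2:=C_1-C_3+C_5,\qquad \ell_3:=2C_2+C_4+C_5$$
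are pairwise orthogonal. A root in their span would lie in the dual of the lattice $A_2\oplus A_1^3$ generated by the $C_i$. The only vectors of square $-2$ in this dual are the roots of $A_2\oplus A_1^3$, and none of them is in the span.

The supports of the three divisors have only $p$ in common. Let $a$ and $b$ be the characters by which $f$ acts on $\OO(C_1)_p=T_pC_2$ and on $\OO(C_2)_p$. In equivariant $K$-theory, $\prod_i(\LL_i-1)$ is the skyscraper at $p$ with character $a(a-1)(b+b^2)$. Its determinant is $a^2$. Thus $\mu_h=a_h^2$, and Theorem~\ref{K3} applies.
\end{proof}

\section{An example}

In the following case $\mu$ can be computed by hand. Let $\zeta:=e^{2\pi i/3}$ and
$$M:=\begin{pmatrix}1&1-\zeta\\1-\zeta&1-3\zeta\end{pmatrix}\in\SL_2(\Z[\zeta]),$$
with eigenvalues $\eta^{\pm1}$, $|\eta|>1$. Reverse the complex structure of $\C^2$ on the second eigenline. On the resulting torus $\C^2/\Z[\zeta]^2$, the maps $\zeta$ and $M$ have eigenvalues $(\zeta,\zeta^{-1})$ and $(\eta,\bar\eta^{-1})$. The minimal resolution $X$ of the quotient by $\zeta$ is a K3 surface with nine disjoint pairs of meeting curves, and $M$ induces an automorphism $f$. Here $k=\Q(\eta/\bar\eta)$ is the quartic field with one complex place defined by
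$$x^4-19x^3+9x^2-19x+1,$$
$F=\Q(\sqrt{37})$, and $\varepsilon=|\eta|^2$.

In terms of eigencoordinates $z_1,z_2$, the functions $z_1^2/z_2$ and $z_2^2/z_1$ are local coordinates at a point where two curves meet. With a suitable labelling, $a=\eta^2\bar\eta$ and $|\mu|=\varepsilon^3$. This number does not lie in $k\subset\C$. It lies in the genus extension $k(\sqrt{-3})$, and its norm to $k$ is $1$.

\section{A product formula at a split place}

In this section $v$ splits in $E$, at least one real place does not, and $\delta$ is positive at the non-split places.

\begin{proposition}\label{split}
Let $B$ be an input for $(E,\delta)$ with $c(m,0)=0$ for all $m$, and let $V\subset V_E$ be a subgroup of finite index fixing $B$. Then, modulo the $\Q$-span of the numbers $\log\epsilon_v$ with $\epsilon\in V_E$,
$$[V_E:V]\,I(B)\equiv\sum_{\substack{\lambda\in E^*/V\\ \delta\lambda\bar\lambda\gg0}}c\big(-Q(\lambda),\lambda\big)\,\sgn(\lambda)\,\log\left|\frac{\lambda_v}{\bar\lambda_v}\right| .$$
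The sum is finite. In particular, a positive power of $J(B)$ equals $\gamma_v$ for some $\gamma\in E^1$.
\end{proposition}

\subsection{Thom forms and degrees}
Let $L$ be an even lattice of signature $(p,s)$, and let $B$ be a weakly holomorphic form of weight $2-(p+s)/2$ for $L$, with rational coefficients and $c(m,0)=0$. Let $\mathbb D$ be the space of negative $s$-planes $z\subset L_\R$, and orient its tautological bundle. A vector $x$ defines the section $z\mapsto x_z$ of this bundle by orthogonal projection.

The Kudla--Millson form $\mathsf T_y(x)$ is the pull-back by $\sqrt y\,x_z$ of the Mathai--Quillen Thom form \cite{Br}. Over a submanifold with a parallel oriented orthonormal frame, in which $x_z$ has coordinates $\xi_j$, it is
\begin{equation}\label{flat}
\mathsf T_y(x)=(2y)^{s/2}e^{-2\pi y|\xi|^2}\,d\xi_1\wedge\dots\wedge d\xi_s .
\end{equation}
Let $\mathsf S_y(x)$ be obtained in the same way from the contraction of the Thom form with the radial vector field, divided by $2y$. Cartan's formula gives $\partial_y\mathsf T_y=d\mathsf S_y$. Put
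$$\Xi_Y:=\int_{\mathcal F_Y}\sum_{x\in L^*}B(\tau)(x)\,q^{Q(x)}\,\mathsf S_y(x)\,du\,dy,\qquad
\Psi_Y:=\sum_{x\in L^*}c\big(-Q(x),x\big)\mathsf T_Y(x).$$
By \cite{KM}, the series $\sum_xB(\tau)(x)q^{Q(x)}\mathsf T_y(x)$ transforms with weight $2$. Multiply it by $d\tau$ and apply Stokes' theorem on $\mathcal F_Y$. Only the top edge contributes, and we obtain
\begin{equation}\label{dXi}
d\,\Xi_Y=\Psi_Y .
\end{equation}

Let $Z\subset\mathbb D$ be the locally finite union of the zero sets of the sections $x_z$ with $c(-Q(x),x)\ne0$. Suppose $\Sigma$ is a compact $s$-chain whose boundary avoids $Z$. For these $x$, the integral $\int_\Sigma\mathsf T_Y(x)$ tends to the degree of $x_z$ on $\Sigma$, which is zero for all but finitely many $x$. The Gaussian factor dominates the growth of the coefficients, so
\begin{equation}\label{degree}
\lim_{Y\to\infty}\int_\Sigma\Psi_Y\in\Q .
\end{equation}
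The same holds in the quotient of $\mathbb D$ by a torsion-free arithmetic group which fixes $B$ and the orientation.

\begin{lemma}\label{lorentz}
If $s=1$ and $z$ is orthogonal to no non-zero vector of $L^*$, then $\Xi(z):=\lim_Y\Xi_Y(z)$ is rational.
\end{lemma}

\begin{proof}
The limit exists off $Z$, as in \eqref{I}. By \eqref{dXi} and \eqref{degree}, any two of its values differ by a rational number.

Suppose first that $L$ has a unimodular hyperbolic plane as a direct summand. Let $\sigma$ be $-1$ on this plane and $1$ on its complement. Then $\sigma$ fixes $B$ and reverses the orientation of the negative lines. Hence $\Xi(\sigma z)=-\Xi(z)$, and $2\,\Xi(z)\in\Q$ for every $z\notin Z$.

In general we use Borcherds' embedding trick \cite[\S8]{Bo}. The theta series of $N_1:=E_8^3$ and of the Leech lattice $N_2$ differ by $720\Delta$. Let $\Xi^{(i)}$ be attached to the lattice $L\oplus N_i$ and the form $B/\Delta$. Since $c(m,0)=0$, the point $z$ avoids the corresponding sets $Z$, and
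$$720\,\Xi(z)=\Xi^{(1)}(z)-\Xi^{(2)}(z).$$
An indefinite even lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least $3$ \cite[Corollary 1.13.5]{Ni}. So the first case applies to both terms.
\end{proof}

\subsection{Proof of Proposition \ref{split}}
Let $w_1=v,w_2,\dots,w_s$ be the split places, and write $\lambda_j$ and $\delta_j$ for the values at $w_j$. The lattice $L$ has signature $(2d-s,s)$, where $1\le s<d$. Let $\Gamma$ be a torsion-free congruence subgroup of $\SO(L)\cap\SO(L_\R)^0$ acting trivially on $L^*/L$. The assertion does not depend on $V$, so we take $V=V_E\cap\Gamma$.

The torus $E^1(\R)^0$ preserves a flat $\R^s\subset\mathbb D$. On it \eqref{flat} holds for $x=\lambda$, with
$$\xi_j=\sqrt{|\delta_j|/2}\,\big(\lambda_je^{t_j}-\mathrm{sign}(\delta_j)\,\bar\lambda_je^{-t_j}\big).$$
Put $\nu:=\delta\lambda\bar\lambda\neq0$ and $t_j(\lambda):=-\frac12\log|\lambda_j/\bar\lambda_j|$. Then $\xi_j$ equals $\mathrm{sign}(\lambda_j)\sqrt{2|\nu_j|}$ times $\sinh(t_j-t_j(\lambda))$ if $\nu_j>0$, and times $\cosh(t_j-t_j(\lambda))$ if $\nu_j<0$. Consequently
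\begin{equation}\label{hecke}
\begin{aligned}
\sqrt{2y}\int_\R e^{-2\pi y\xi_j^2}\,d\xi_j&=\mathrm{sign}(\lambda_j)\,\mathbf 1_{\nu_j>0},\\
\sqrt{2y}\int_\R\xi_je^{-2\pi y\xi_j^2}\,dt_j&=\mathrm{sign}(\lambda_j)\,e^{4\pi y\nu_j}\,\mathbf 1_{\nu_j<0},
\end{aligned}
\end{equation}
both integrals being over $t_j\in\R$.

A basis $\epsilon_1,\dots,\epsilon_s$ of $V$ acts on the flat by translations. Let $\mathcal R$ be a fundamental parallelepiped for this basis, and let $\mathcal R_i$ be one of the two faces identified by $\epsilon_i$. The set $Z$ meets the flat in a discrete set, so a generic translate of $\mathcal R$ has boundary disjoint from $Z$. Unfolding and using \eqref{hecke}, we find
$$\int_{\mathcal R}dt_1\wedge\Xi_Y=\frac{[V_E:V]}2\int_{\mathcal F_Y}\vartheta_{E,\delta}\big(B(\tau);\tau\big)\frac{du\,dy}y .$$
On the other hand, Stokes' theorem for $t_1\Xi_Y$ and \eqref{dXi} give
$$\int_{\mathcal R}dt_1\wedge\Xi_Y=-\int_{\mathcal R}t_1\Psi_Y+\sum_{i=1}^s\pm\log(\epsilon_i)_v\int_{\mathcal R_i}\Xi_Y .$$

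The section attached to $\lambda\ne0$ vanishes somewhere on the flat exactly when $\nu\gg0$. It then vanishes only at $t(\lambda)$, with local degree $\sgn(\lambda)$. The $\lambda$ with $t(\lambda)\in\mathcal R$ represent the orbits of $V$. Hence $-\int_{\mathcal R}t_1\Psi_Y$ tends to one half of the sum in the proposition, and this sum is finite.

It remains to show that $\lim_Y\int_{\mathcal R_i}\Xi_Y$ is rational. For $s=1$ this is Lemma~\ref{lorentz}. For $s\ge2$ the face $\mathcal R_i$ projects to an $(s-1)$-cycle in $\Gamma\backslash\mathbb D$. We use the following theorem of Bader and Sauer \cite{BS}: if $\Gamma$ is a lattice in a connected simple Lie group with finite centre and real rank $s$, then every class in $H^j(\Gamma,\R)$ with $j<s$ is represented by an invariant form on the symmetric space.

An invariant form restricts on the flat to a constant form which is invariant under each reflection $t_j\mapsto-t_j$. In positive degree it therefore restricts to zero. Thus $\mathcal R_i$ bounds a compact chain $\Sigma_i$ with rational coefficients in $\Gamma\backslash\mathbb D$. Then $\int_{\mathcal R_i}\Xi_Y=\int_{\Sigma_i}\Psi_Y$, and \eqref{degree} completes the proof.\qed

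\section{Proof of Theorem \ref{Main}}

For a character $\psi:\Cl\to\{\pm1\}$ put $J_\psi:=\prod_{h\in\Cl}J(hB)^{\psi(h)}$. By \eqref{sign}, $J_\psi=1$ unless $\psi(\gamma)=\sgn(\gamma)$ for all $\gamma\in k^1$. Assume this condition. It says that $\psi$, regarded as a character of $k^1\backslash k^1(\A)$, is the sign character at every split real place.

\subsection{Changing the quadratic extension}
The Hecke character $x\mapsto\psi(x/\bar x)$ of $k$ is invariant under conjugation, so it equals $\chi\circ N_{k/F}$ for a Hecke character $\chi$ of $F$. It is trivial on the id\`eles of $F$, so $\chi^2=1$. Let $\chi_k$ be the character of $k/F$. Replacing $\chi$ by $\chi\chi_k$ if necessary, we make $\chi$ trivial at $v$.

Let $E/F$ be the extension cut out by $\chi$. The place $v$ splits in $E$, and the real places which split in $k$ do not. So $E$ is a field of the kind considered in Section 4, and $kE$ is the quadratic extension of $k$ cut out by $\psi$. Define a character $\psi'$ of $E^1\backslash E^1(\A)$ by $\psi'(x/\bar x):=\chi_k(x\bar x)$. It is quadratic, and it is the sign character at every split real place.

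For a sufficiently small compact open subgroup $\mathcal U'\subset\widehat E^1$, let $\Pi$ be the operator $\sum_h\psi'(h)h$, where $h$ runs over fixed representatives of $E^1_+\backslash\widehat E^1/\mathcal U'$.

\begin{lemma}\label{transfer}
Let $\varphi$ be a $\mathcal U$-invariant, $\Q$-valued Schwartz function on $\widehat k$. For $\mathcal U'$ small enough, there are finitely many $\delta_i\in F^*$, positive at the real places not split in $E$, and $\mathcal U'$-invariant $\Q$-valued Schwartz functions $\varphi_i$ on $\widehat E$, such that
$$\sum_{h\in\Cl}\psi(h)\,\vartheta_{k,\delta}(h\varphi;z)=\sum_i\vartheta_{E,\delta_i}(\Pi\varphi_i;z).$$
\end{lemma}

\begin{proof}
Let $\Theta(k,\psi)$ be the space of automorphic forms on $\SL_2(\A_F)$ spanned by the theta lifts of $\psi$ for all the binary forms $\delta N_{k/F}$. We use two standard facts \cite{ST}, \cite[\S12]{JL}, \cite[\S6]{LL}. First, if $\beta$ is a Hecke character of $k$ extending $\psi\neq1$, then $\Theta(k,\psi)$ is the space of restrictions to $\SL_2$ of the forms in the cuspidal representation $\pi(\beta)$ of $\mathrm{GL}_2$ induced from $\beta$. Second, a cuspidal representation invariant under twist by the character of a quadratic extension is induced from that extension, by a Hecke character which is unique up to conjugation.

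The conjugate of $\beta$ is $\beta\cdot(\chi\circ N_{k/F})$. So $\pi(\beta)$ is invariant under twist by $\chi$, and $\pi(\beta)=\pi(\beta')$ for a Hecke character $\beta'$ of $E$. Since $\pi(\beta')$ is invariant under twist by $\chi_k$, the conjugate of $\beta'$ is $\beta'\cdot(\chi_k\circ N_{E/F})$. This says that $\beta'$ extends $\psi'$. Therefore $\Theta(k,\psi)=\Theta(E,\psi')$.

Now take the forms of weight $-1$ at $v$ and weight $1$ at the other real places. At a non-split place, an $\SO(2)$-invariant Schwartz function of weight $\pm1$ is a multiple of the Gaussian, and the binary form must have sign $\pm$. At a split place, the vectors of weight $\pm1$ in the Fock model are generated under $\mathfrak{so}(1,1)$ by the Gaussian times the positive, respectively negative, coordinate. The lift of the sign character kills the image of $\mathfrak{so}(1,1)$, so only this generator is needed. Its integral over the torus is computed as in \eqref{hecke}. Hence the forms of this weight in the two spaces are spanned by the series on the two sides of the lemma.

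This proves the identity with complex-valued $\varphi_i$. The Fourier coefficients of \eqref{theta} are rational linear forms in the values of the Schwartz function. So we may compose the $\varphi_i$ with a $\Q$-linear projection $\C\to\Q$.
\end{proof}

\subsection{End of the proof}
Write $B=\sum_jb_j\varphi_j$, where the $\varphi_j$ are $\Q$-valued and $\mathcal U$-invariant, and the $b_j$ are scalar forms with rational coefficients. Apply Lemma~\ref{transfer} to each $\varphi_j$, and put $A_i:=\sum_jb_j\varphi_{ij}$. We obtain
\begin{equation}\label{sum}
y\sum_{h\in\Cl}\psi(h)\,\vartheta_{k,\delta}\big(hB(\tau);\tau\big)=y\sum_i\vartheta_{E,\delta_i}\big(\Pi A_i(\tau);\tau\big).
\end{equation}
Let $n$ be a common multiple of all the levels involved, and let $\rho_i$ be the Weil representation for $(E,\delta_i)$. Define $A_i'$ as the average of $\rho_i(\gamma)^{-1}(A_i|_{2-d}\gamma)$ over $\gamma\in\SL_2(\Z/n)$. The left-hand side of \eqref{sum} is $\SL_2(\Z)$-invariant, and $\Pi$ commutes with $\rho_i$. Hence \eqref{sum} remains true with $A_i'$ in place of $A_i$.

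The coefficients of $A_i'$ lie in $\Q(e^{2\pi i/n})$. The automorphism $e^{2\pi i/n}\mapsto e^{2\pi ia/n}$ acts both on $b_j|\gamma$ and on $\rho_i(\gamma)$ by replacing $\gamma$ with its conjugate under $\mathrm{diag}(a,1)$ \cite{McG}. It thus permutes the terms of the average, so the coefficients are rational.

Therefore $B_i:=\Pi A_i'$ is an input for $(E,\delta_i)$. It vanishes at $\lambda=0$, because $\sum_h\psi'(h)=0$. Integrating \eqref{sum} gives $J_\psi=\prod_iJ(B_i)$. By Proposition~\ref{split}, some positive power $J_\psi^m$ lies in $E^1\subset kE\subset H_{\rm gen}$. The non-trivial automorphism of $kE/k$ acts on $E^1$ by inversion, so
$$\sigma_h(J_\psi^m)=J_\psi^{m\psi(h)}\qquad\qquad(h\in\Cl).$$
The theorem now follows from $J_\G^{[\Cl:\Cl^2]}=\prod_\psi J_\psi^{\psi(\G)}$.\qed

\section{Proof of Theorem \ref{K3}}

Put $P(x):=(x\cdot\ell_1)(x\cdot\ell_2)(x\cdot\ell_3)$. Identify $T_\Q$ with $k$, so that $-\lambda^2/2=\mathrm{Tr}_{F/\Q}(\delta\lambda\bar\lambda)$ for some $\delta\in F^*$. Define
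\begin{equation}\label{BX}
B_X(\tau)(\lambda):=\frac1{\Delta(\tau)}\sum_{\substack{x\in\NS^*\\x+\lambda\in\Lambda}}P(x)\,q^{-x^2/2}\qquad\qquad(\lambda\in T^*/T).
\end{equation}
The polynomial $P$ is harmonic, so $B_X$ has weight $(11-d)+3-12=2-d$. As $\Lambda$ is unimodular, $B_X$ is an input for $(k,\delta)$. Moreover $B_{X_h}=hB_X$. Theorem~\ref{K3} will therefore follow from Theorem~\ref{Main} and the formula
\begin{equation}\label{bridge}
4\log|\mu|=\pm[V_k:\langle g\rangle]\,I(B_X),
\end{equation}
in which the sign is the same for all the $X_h$. We prove \eqref{bridge} by deforming $X$.

\subsection{Wall crossing}
Let $T_0\subset\Lambda_\R$ be the orthogonal complement of the $\ell_i$. It has signature $(3,16)$, and its period domain is
$$\Omega:=\{\omega\in\mathbb P(T_0\otimes\C)\ |\ \omega^2=0,\ \omega\cdot\bar\omega>0\}.$$
Orient the positive $3$-planes of $\Lambda_\R$ continuously, so that $(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega,\kappa)$ is positive for the period and a K\"ahler class of $X$. Call $\kappa\in\Lambda_\R$ \emph{admissible} for $\omega\in\Omega$ if $\kappa\cdot\omega=0$, $\kappa^2>0$, this triple is positive, and no root is orthogonal to both $\omega$ and $\kappa$.

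There is then a marked K3 surface with period $\omega$ and K\"ahler class $\kappa$. It is unique up to unique isomorphism, and depends only on the Weyl chamber of $\kappa$ \cite{BR}\cite[Chapters 7 and 8]{Hu}. If $\kappa(\omega)$ is admissible and continuous on an open subset of $\Omega$, these surfaces form a holomorphic family. Their lines $D_X$ form a holomorphic line bundle $\D_\kappa$.

\begin{lemma}\label{wall}
For two such functions $\kappa$ and $\kappa'$, the Torelli identification at the generic points extends to an isomorphism
$$\D_{\kappa'}=\D_\kappa\Big(-\sum_rP(r)Z_r\Big),\qquad Z_r:=\{\omega\ |\ r\cdot\omega=0,\ \ r\cdot\kappa(\omega)>0>r\cdot\kappa'(\omega)\},$$
where $r$ runs over the roots.
\end{lemma}

\begin{proof}
The assertion is local, and only finitely many walls separate $\kappa$ from $\kappa'$. So we may cross a single wall $r^\perp$, and compute the order of the identification on a disc transverse to $Z_r$. In the first family $r$ is the class of a smooth rational curve with normal bundle $\OO(-1)^2$. The second family is the flop of this curve \cite[\S7]{BR}.

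Let $\mathcal E=\mathbb P^1\times\mathbb P^1$ be the exceptional divisor of the common blow-up. If $\LL$ has degree $a$ on the curve, its transform is $\LL(a\mathcal E)$, and $\LL(j\mathcal E)|_{\mathcal E}=\OO(a-j,-j)$. For $a\ge0$, the determinant of cohomology is thus twisted by the origin of the disc with multiplicity
$$\sum_{j=1}^a(a-j+1)(1-j)=-\frac{a^3-a}6 .$$
Exchanging the two families gives the same polynomial for $a<0$. Its alternating sum over $S\subset\{1,2,3\}$ is $-P(r)$.
\end{proof}

\subsection{Harmonic functions attached to line bundles}
Let $\mathcal P$ be the manifold of pairs $(W,\alpha)$, where $W\subset T_0$ is a positive $3$-plane, $\alpha\in T_0$ is orthogonal to $W$, and $\alpha^2=-1$. A \emph{slice} is a connected component of the set of pairs with a given sum $U=W\oplus\R\alpha$. It is a hyperbolic $3$-space.

The conic $\mathcal C_W:=\Omega\cap\mathbb P(W_\C)$ lies on the quadric surface of isotropic lines in $U_\C$. For $\omega$ near $\mathcal C_W$, let $\kappa_W(\omega)$ be the positively oriented unit vector in $W\cap\omega^\perp$. At $\omega\in\mathcal C_W$ the conic has direction $\kappa=\kappa_W(\omega)$, and the two rulings of the quadric have directions $\kappa\pm\alpha$. Let $\mathsf J$ be the holomorphic involution of the tangent bundle of the quadric which is $\pm1$ on these rulings. Thus $\mathsf J\kappa=\alpha$.

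Let $\LL$ be a holomorphic line bundle near $\mathcal C_W$. Choose a Hermitian metric with Chern form $c_1$, and put
$$\phi_\LL(W,\alpha):=\frac12\int_{\mathcal C_W}c_1\circ\mathsf J ,$$
where $\mathsf J$ is applied to the holomorphic argument. A change of metric alters the integrand by an exact form. The function $\phi_\LL$ is smooth, additive in $\LL$, and odd in $\alpha$.

\begin{lemma}\label{higgs}
\begin{enumerate}[$(i)$]
\item Let $Z$ be a piece of a hyperplane $r^\perp$, with $r$ real, which meets $\mathcal C_W$ transversally at the single point $\omega$. Then $2\phi_{\OO(Z)}=(r\cdot\alpha)/(r\cdot\kappa_W(\omega))$. In particular $\phi_{\OO(1)}=0$.
\item $\phi_\LL$ is harmonic on the slices.
\item Suppose $\LL$ has degree $0$ on $\mathcal C_W$. Fix $\omega\in\mathcal C_W$, and put $\kappa_t:=\kappa\cosh t+\alpha\sinh t$, $\alpha_t:=d\kappa_t/dt$ and $W_t:=\langle\mathrm{Re}\,\omega,\mathrm{Im}\,\omega,\kappa_t\rangle$. If $s_t$ trivializes $\LL$ on $\mathcal C_{W_t}$, then
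$$\frac d{dt}\log\big(s_t(\omega)/s_t(\bar\omega)\big)=2\phi_\LL(W_t,\alpha_t).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Stokes' theorem shows, as in the usual computation of the degree, that $2\phi_{\OO(Z)}$ is the residue of $d\log(r\cdot\omega)\circ\mathsf J$ on the conic. This gives the formula in $(i)$. A whole hyperplane meets the conic in two points with opposite vectors $\kappa$, so $\phi_{\OO(1)}=0$.

Replacing $\LL$ by $\LL^2\otimes\OO(-\deg\LL)$, we may assume in $(ii)$ that the degree is $0$. Normalize $\omega\cdot\bar\omega=1/2$ and put $e_\pm:=(\kappa\pm\alpha)/2$. Parametrize the quadric by
$$(a,c)\longmapsto\omega+ae_+-c^{-1}e_-+ac^{-1}\bar\omega .$$
Then $\mathsf J\partial_a=\partial_a$ and $\mathsf J\partial_c=-\partial_c$. In upper half-space coordinates $(z,\eta)$ on the slice, the conics are
$$a=z+\eta\zeta,\qquad c=\bar z-\eta/\zeta\qquad\qquad(\zeta\in\mathbb P^1).$$
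The plane $W_t$ corresponds to $(0,e^t)$, and there $\zeta=0,\infty$ correspond to $\omega,\bar\omega$.

Choose frames $n_0$ and $n_\infty$ of $\LL$ near the discs $|\zeta|\le1$ and $|\zeta|\ge1$ of $\mathcal C_W$. Since the degree is $0$, we have $n_\infty=e^{A(a,c)}n_0$ near the unit circle, with $A$ holomorphic. Put
$$G(z,\eta):=\frac1{2\pi i}\oint A(z+\eta\zeta,\bar z-\eta/\zeta)\frac{d\zeta}\zeta .$$
By Stokes' theorem, $2\phi_\LL=\frac1{2\pi i}\oint(A_a\,da-A_c\,dc)=\eta G_\eta$. Direct differentiation gives
$$G_{\eta\eta}+\frac{G_\eta}\eta+4G_{z\bar z}=\frac1{2\pi i\eta}\oint d\big(\zeta A_a+\zeta^{-1}A_c\big)=0 .$$
Hence $\eta G_\eta$ is killed by the hyperbolic Laplacian $\eta^2(\partial_\eta^2+4\partial_z\partial_{\bar z})-\eta\partial_\eta$. This proves $(ii)$.

On $\mathcal C_{W_t}$ write $A=A_++A_-$, separating the non-negative from the negative powers of $\zeta$. Then $s_t=e^{A_+}n_0=e^{-A_-}n_\infty$ is a trivialization, and $s_t(\omega)/s_t(\bar\omega)=e^{G(0,e^t)}n_0(\omega)/n_\infty(\bar\omega)$. This proves $(iii)$.
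\end{proof}

Let $R_W$ be the finite set of roots orthogonal to $W$. The planes with $R_W=\varnothing$ form a dense open set, since no root lies in the span of the $\ell_i$. For any $W$, choose a positive system $R_W^+$ and a small vector $\rho$ in its span which is positive on $R_W^+$. Adding to $\kappa_W(\omega)$ the projection of $\rho$ to $\omega^\perp$ gives an admissible function near $\mathcal C_W$. Let $\D_W$ be the corresponding line bundle, and put $\phi_W:=\phi_{\D_W}$.

Let $W'$ be close to $W$, with $R_{W'}=\varnothing$. In Lemma~\ref{wall}, applied to $\D_W$ and $\D_{W'}$, only the roots $r\in R_W^+$ occur. The divisor $Z_r$ meets $\mathcal C_{W'}$ at the point where $\kappa_{W'}=-r_{W'}/|r_{W'}|$, with $r_{W'}$ the projection of $r$ to $W'$. So Lemma~\ref{higgs}$(i)$ gives
\begin{equation}\label{sing}
\phi_{W'}(W',\alpha)=\phi_W(W',\alpha)+\frac14\sum_{r\in R_W}P(r)\frac{r\cdot\alpha}{|r_{W'}|}.
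\end{equation}

\subsection{Comparison with a theta integral}
The polynomial $P(x)(x\cdot\alpha)$ is harmonic on $W^\perp\subset\Lambda_\R$. By \cite[Theorem 4.1]{Bo}, the series
$$\Theta(\tau;W,\alpha):=y^{3/2}\sum_{x\in\Lambda}P(x)\,(x\cdot\alpha)\,q^{-x^2/2}e^{-2\pi yx_W^2}$$
has weight $12$. Put
$$\Phi(W,\alpha):=\frac{\sqrt2}4\lim_{Y\to\infty}\int_{\mathcal F_Y}\frac{\Theta(\tau;W,\alpha)}{\Delta(\tau)}\frac{du\,dy}{y^2}.$$

\begin{proposition}\label{compare}
If $\alpha$ is orthogonal to $R_W$, this limit exists and equals $\phi_W(W,\alpha)$.
\end{proposition}

\begin{proof}
Write $1/\Delta=\sum_{n\ge-1}p_nq^n$, with $p_{-1}=1$. The region $y\ge1$ contributes
$$\frac{\sqrt2}4\sum_{x\in\Lambda}p_{x^2/2}\,P(x)\,(x\cdot\alpha)\int_1^\infty y^{-1/2}e^{-2\pi yx_W^2}\,dy .$$
Near a given $W$ this sum is smooth, apart from the terms with $x\in R_W$. For these we use $\int_0^\infty y^{-1/2}e^{-2\pi ya^2}dy=1/(\sqrt2\,|a|)$. It follows that $\Phi$ has exactly the singular part in \eqref{sing}. It also follows that, when $\alpha\perp R_W$, the limit exists and equals the value of the smooth part.

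Hence $\phi_W(W,\alpha)-\Phi(W,\alpha)$ extends from the set where $R_W=\varnothing$ to a smooth function $\Upsilon$ on $\mathcal P$. We must prove that $\Upsilon=0$.

First we show that $\Phi$ is harmonic on the slices where $R_W=\varnothing$. On a slice, $t:=x\cdot\alpha$ satisfies $\nabla^2t=3t$ and $|\nabla t|^2=x_W^2=x_U^2+t^2$. Therefore
$$y^{-1/2}\,\nabla^2\big(te^{-2\pi yx_W^2}\big)=-8\pi\,\partial_y\Big(y^{3/2}\Big(t^3-\frac{3t}{4\pi y}\Big)e^{-2\pi yx_W^2}\Big).$$
Replacing $x\cdot\alpha$ by $t^3-3t/(4\pi y)$ in $\Theta$ gives a series $\Theta_3$ of weight $14$, again by \cite[Theorem 4.1]{Bo}. As in \eqref{dXi}, $\nabla^2\Phi$ is a multiple of the limit of the constant Fourier coefficient of $\Theta_3/\Delta$ as $y\to\infty$. This limit is $0$. By Lemma~\ref{higgs}$(ii)$ and continuity, $\Upsilon$ is harmonic on every slice.

Let $\Gamma$ be the group of isometries of $\Lambda$ which fix the $\ell_i$ and lie in $\mathbf G:=\SO(T_0)^0$. It is a lattice in $\mathbf G$. Changing the marking shows that $\Upsilon$ is $\Gamma$-invariant. By the Hasse--Minkowski theorem, $T_0$ contains a rational subspace isometric to the anisotropic form $x_1^2+x_2^2+x_3^2-7x_4^2$. The corresponding slice has compact quotient by its stabilizer in $\Gamma$, and so do all its rational translates. By the maximum principle $\Upsilon$ is constant on each of them. These slices are dense, so $\Upsilon$ is constant on every slice.

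Now $\mathbf G$ acts transitively on $\mathcal P$, so $\Upsilon$ lifts to a continuous function on $\Gamma\backslash\mathbf G$ which is invariant under $\SO(3,1)^0$. By Moore's ergodicity theorem it is constant. Since it is odd in $\alpha$, it is $0$.
\end{proof}

\subsection{End of the proof}
Return to $(X,f)$ and its period $\omega$. Let $e_\pm\in T_\R$ be eigenvectors of $g$ for $\varepsilon^{\pm1}$ in the closure of the positive cone, with $e_+\cdot e_-=1/2$. Put $\kappa_t:=e^te_++e^{-t}e_-$, and define $\alpha_t$ and $W_t$ as in Lemma~\ref{higgs}. Then $g$ translates $t$ by $\log\varepsilon$.

For all $t$, the set $R_{W_t}$ consists of the roots of $\NS$, and these are orthogonal to $\alpha_t$. We take the effective roots as the positive system. Then $\kappa_t+\rho$ is a K\"ahler class of $X$. The bundles $\D_{W_t}$ agree for nearby values of $t$, and their fibre at $\omega$ is $D_X$.

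The complex conjugate surface $\overline X$ has period $\bar\omega$ and K\"ahler class $-\kappa_t-\rho$. On it, $\ell_i$ is the class of $\overline\LL_i^{\,-1}$. By Serre duality, inverting all three $\LL_i$ inverts $D_X$. So $f$ acts on $D_{\overline X}$ by $\bar\mu^{-1}$. The fibre of $\D_{W_t}$ at $\bar\omega$ corresponds instead to the class $-\kappa_t+\rho$. By Lemma~\ref{wall} it differs from $D_{\overline X}$ by a twist along hyperplanes $r^\perp$ with $gr=r$. This changes the action of $g$ by a power of its eigenvalue on $\bar\omega$, which has absolute value $1$.

Apply Lemma~\ref{higgs}$(iii)$ to $\LL:=\D_{W_t}^2\otimes\OO(-\deg\D_{W_t})$, for which $\phi_\LL=2\phi_{W_t}$. The isometry $g$ carries a trivialization on $\mathcal C_{W_0}$ to one on $\mathcal C_{W_{\log\varepsilon}}$. It acts on $\LL_\omega\otimes\LL_{\bar\omega}^{-1}$ by a number of absolute value $|\mu|^4$. With Proposition~\ref{compare}, and since $\Phi$ is real, we get
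$$\log|\mu|=\int_0^{\log\varepsilon}\Phi(W_t,\alpha_t)\,dt .$$

Finally, unfold this integral over the $g$-orbits in $\Lambda$. Let $\lambda\in T^*$ be the projection of $x\in\Lambda$, and put $\nu:=\delta\lambda\bar\lambda$. The terms with $\lambda=0$ vanish. For the others $x_{W_t}^2=-2\nu_v+(x\cdot\kappa_t)^2$, and
$$\int_\R(x\cdot\alpha_t)\,e^{-2\pi y(x\cdot\kappa_t)^2}dt=\frac{\mathrm{sign}(x\cdot e_+)-\mathrm{sign}(x\cdot e_-)}{2\sqrt{2y}}.$$
This vanishes unless $\nu$ is positive at the split place. In that case it equals $\pm\sgn(\lambda)/\sqrt{2y}$, with a sign depending only on the identification of $T_\Q$ with $k$ and on the chosen real embedding. At the non-split places $\delta$ has the signs required in the definition of $\mathbf e(\nu;z)$. Comparing with \eqref{theta} and \eqref{BX},
$$\frac1{\Delta(\tau)}\int_0^{\log\varepsilon}\Theta(\tau;W_t,\alpha_t)\,dt=\pm\frac{[V_k:\langle g\rangle]}{\sqrt2}\;y\,\vartheta_{k,\delta}\big(B_X(\tau);\tau\big).$$
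This proves \eqref{bridge}, and with it Theorem~\ref{K3}.\qed

\begin{thebibliography}{XXXX}
\bibitem[BS]{BS} U. Bader and R. Sauer, {\it Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.
\bibitem[BCG]{BCG} N. Bergeron, P. Charollois and L. Garc\'ia, {\it Elliptic units for complex cubic fields}, arXiv:2311.04110.
\bibitem[Bo]{Bo} R. Borcherds, {\it Automorphic forms with singularities on Grassmannians}, Invent.\ Math.\ {\bf132} (1998), 491--562.
\bibitem[Br]{Br} R. Branchereau, {\it The Kudla--Millson form via the Mathai--Quillen formalism}, Canad.\ J. Math.\ {\bf76} (2024).
\bibitem[BF]{BF} J. Bruinier and J. Funke, {\it On two geometric theta lifts}, Duke Math.\ J. {\bf125} (2004), 45--90.
\bibitem[BKY]{BKY} J. Bruinier, S. Kudla and T. Yang, {\it Special values of Green functions at big CM points}, Int.\ Math.\ Res.\ Not.\ (2012), 1917--1967.
\bibitem[BLY]{BLY} J. Bruinier, Y. Li and T. Yang, {\it Deformations of theta integrals and a conjecture of Gross--Zagier}, arXiv:2204.10604.
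\bibitem[BR]{BR} D. Burns and M. Rapoport, {\it On the Torelli problem for k\"ahlerian K3 surfaces}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf8} (1975), 235--273.
\bibitem[CD]{CD} P. Charollois and H. Darmon, {\it Arguments des unit\'es de Stark et p\'eriodes de s\'eries d'Eisenstein}, Algebra Number Theory {\bf2} (2008), 655--688.
\bibitem[CL]{CL} P. Charollois and Y. Li, {\it Harmonic Maass forms associated to real quadratic fields}, J. Eur.\ Math.\ Soc.\ {\bf22} (2020), 1115--1148.
\bibitem[DGL]{DGL} H. Darmon, L. Gehrmann and M. Lipnowski, {\it Rigid meromorphic cocycles for orthogonal groups}, arXiv:2308.14433.
\bibitem[DV]{DV} H. Darmon and J. Vonk, {\it Singular moduli for real quadratic fields: a rigid analytic approach}, Duke Math.\ J. {\bf170} (2021), 23--93.
\bibitem[DF]{DF} F. D\'iaz y D\'iaz and E. Friedman, {\it Signed fundamental domains for totally real number fields}, arXiv:1303.3989.
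\bibitem[Es]{Es} M. Espinoza, {\it Signed Shintani cones for number fields with one complex place}, arXiv:1903.07095.
\bibitem[EF]{EF} M. Espinoza and E. Friedman, {\it Twisters and signed fundamental domains for number fields}, arXiv:1903.07089.
\bibitem[GZ]{GZ} B. Gross and D. Zagier, {\it On singular moduli}, J. Reine Angew.\ Math.\ {\bf355} (1985), 191--220.
\bibitem[Hi]{Hi} N. Hitchin, {\it Monopoles and geodesics}, Comm.\ Math.\ Phys.\ {\bf83} (1982), 579--602.
\bibitem[HM]{HM} B. Howard and K. Madapusi Pera, {\it Arithmetic of Borcherds products}, arXiv:1710.00347.
\bibitem[Hu]{Hu} D. Huybrechts, {\it Lectures on K3 surfaces}, Cambridge University Press (2016).
\bibitem[IT]{IT} K. Iwasaki and Y. Takada, {\it K3 surfaces, Picard numbers and Siegel disks}, arXiv:2111.03787.
\bibitem[JL]{JL} H. Jacquet and R. Langlands, {\it Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math.\ {\bf114}, Springer (1970).
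\bibitem[KOP]{KOP} E. Kiritsis, N. Obers and B. Pioline, {\it Heterotic/type II triality and instantons on $K_3$}, arXiv:hep-th/0001083.
\bibitem[KM]{KM} S. Kudla and J. Millson, {\it Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ.\ Math.\ IH\'ES {\bf71} (1990), 121--172.
\bibitem[LL]{LL} J.-P. Labesse and R. Langlands, {\it $L$-indistinguishability for $\SL(2)$}, Canad.\ J. Math.\ {\bf31} (1979), 726--785.
\bibitem[McG]{McG} W. McGraw, {\it The rationality of vector valued modular forms associated with the Weil representation}, Math.\ Ann.\ {\bf326} (2003), 105--122.
\bibitem[McM]{McM} C. McMullen, {\it Dynamics on K3 surfaces: Salem numbers and Siegel disks}, J. Reine Angew.\ Math.\ {\bf545} (2002), 201--233.
\bibitem[Mo]{Mo} P. Morain, {\it Geometric families of multiple elliptic Gamma functions and arithmetic applications, III}, arXiv:2610.12169.
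\bibitem[Ni]{Ni} V. Nikulin, {\it Integral symmetric bilinear forms and some of their applications}, Math.\ USSR Izv.\ {\bf14} (1980), 103--167.
\bibitem[RW]{RW} D. Radchenko and C. Wheeler, {\it Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.
\bibitem[RS]{RS} T. Ren and R. Sczech, {\it A refinement of Stark's conjecture over complex cubic number fields}, J. Number Th.\ {\bf129} (2009), 831--857.
\bibitem[ST]{ST} J. Shalika and S. Tanaka, {\it On an explicit construction of a certain class of automorphic forms}, Amer.\ J. Math.\ {\bf91} (1969), 1049--1076.
\bibitem[Sh]{Sh} T. Shintani, {\it A remark on zeta functions of algebraic number fields}, Automorphic Forms, Representation Theory and Arithmetic (Bombay 1979), Springer (1981).
\end{thebibliography}
\end{document}
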